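\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd,amsthm}

\def\OO{\mathcal O}
\def\cP{\mathcal P}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\FF{\mathbb F}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\Qbar{\overline{\mathbb Q}}
\def\Pic{\mathrm{Pic}^0}
\def\Fr{\mathrm{Fr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumptions}[theorem]{Assumptions/Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Unit roots and non-vanishing]{Unit roots and non-vanishing:\\ the theorems of Ein and Lazarsfeld in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
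Let $X$ be a normal proper variety in characteristic $p>0$, with a generically finite map to an arbitrary abelian variety $A$ whose image is not fibred by tori. We show that $\omega_X\otimes P$ has a non-zero section for every $P\in\Pic A$. The sections come from Frobenius eigenvalues which are $p$-adic units. It follows that irreducible theta divisors have canonical (equivalently, pseudo-rational) singularities in every characteristic.
\end{abstract}

\maketitle
\setlength{\parskip}{.07in}

\section{Introduction}

Unless otherwise stated, a \emph{variety} is an integral scheme, proper over an algebraically closed field $k$ of characteristic $p>0$. A subvariety of an abelian variety is \emph{fibred by tori} if it is stable under translation by a non-zero abelian subvariety. We prove two things:

\noindent (1) the non-vanishing of all paracanonical systems on a variety which is generically finite over a subvariety, not fibred by tori, of an abelian variety (Theorem \ref{main});

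\noindent (2) as a consequence, the theorem of Ein and Lazarsfeld on the singularities of theta divisors, for every principally polarized abelian variety over $k$ (Theorem \ref{theta}). This yields the characterization of products by the multiplicities of the theta divisor (Corollary \ref{mult}).

The point, in both cases, is that the abelian variety may have supersingular factors. Resolution of singularities is not assumed. We now describe the results and their background.

\subsection{Motivation: the argument of Ein and Lazarsfeld}
Let $X$ be a smooth complex projective variety and $f:X\to A$ a generically finite map to an abelian variety. The generic vanishing theorem of Green and Lazarsfeld \cite{GL} gives $h^0(\omega_X\otimes f^*P)=\chi(\omega_X)$ for general $P\in\Pic A$. Extending a result of Kawamata and Viehweg \cite{KV}, Ein and Lazarsfeld \cite{EL} showed that this number is positive unless $f(X)$ is fibred by tori. Applying this to a resolution of an irreducible theta divisor $\Theta$, they deduced that $\Theta$ is normal with rational singularities. This settled a conjecture of Arbarello and De Concini \cite{AD}.

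In characteristic $p$ generic vanishing is false (\cite{HK}, \cite{Fi}). Hacon and Patakfalvi found a substitute, valid up to Frobenius nilpotence (\cite{HP1}, \cite{HP2}, see also \cite{Ba1}). Its support loci are stable under multiplication by $p$. When $A$ has no supersingular factor this forces them to be unions of translates of abelian subvarieties, which is what the complex argument needs. In a supersingular abelian variety, however, every subvariety defined over a finite field is stable under a power of $p$, and the method gives no such conclusion.

\subsection{Non-vanishing}
Our main result makes no assumption on $A$.

\begin{theorem}\label{main}
Let $X$ be a normal variety and let $f:X\to A$ be a morphism to an abelian variety, generically finite onto its image. If $f(X)$ is not fibred by tori, then
\[H^0(X,\omega_X\otimes f^*P)\neq 0\qquad\text{for all }P\in\Pic A.\]
\end{theorem}

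The map $f$ may be inseparable. When $f$ is birational onto its image the hypothesis is also necessary\footnote{If $Z=f(X)$ is stable under an abelian subvariety $B$ and $P_{|B}$ is non-trivial, then $P^{-1}_{|Z}$ has no cohomology. Hence $H^0(X,\omega_X\otimes f^*P)\subset H^0(Z,\omega_Z\otimes P)=0$.}. Besides \cite{HP2}, the closest earlier results are due to Baudin. He proved that $H^0(X,\omega_X)\ne0$ for every normal variety of maximal Albanese dimension \cite{Ba1}, and that $\chi(\omega_X)\ge0$ if in addition $X$ is smooth and weakly ordinary \cite{Ba2}. Theorem \ref{main} makes no assertion about $\chi(\omega_X)$.

\subsection{Unit roots}\label{sketch}
By specialization we may suppose that $k=\overline\FF_p$. Call a character of finite order of $\pi_1(A)$ \emph{tame} if its order is prime to $p$, and \emph{wild} if its order is a power of $p$ (so the trivial character is both). Let $H^i_p(X,\chi)$ denote the \'etale cohomology of the rank one $\Qbar_p$-local system on $X$ defined by a character $\chi$. Theorem \ref{main} is deduced from the following statement.

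\begin{theorem}\label{unit}
Let $k=\overline\FF_p$. Let $X$ be a variety of dimension $d$ and let $f:X\to A$ be generically finite onto an image which is not fibred by tori. Then there is a tame character $\chi$ such that $H^d_p(X,\chi\psi)\ne0$ for every wild character $\psi$.
\end{theorem}

The idea is easiest to see when $X$ is a smooth subvariety of an abelian variety of $p$-rank zero over $\FF_q$. Then $H^i_p(X,\chi)$ accounts for those Frobenius eigenvalues on twisted $\ell$-adic cohomology which are $p$-adic units. Their sum, with signs, is congruent to $\sum_{x\in X(\FF_q)}\chi(x)$. Since $A(\FF_q)$ has order prime to $p$, Fourier inversion is available modulo $p$, so some of these sums are units.

On the other hand, generic vanishing does hold in $\ell$-adic cohomology, by a theorem of Weissauer \cite{We}, and its exceptional characters are governed by finitely many abelian subvarieties. As $X$ is stable under none of them, we can find a unit at a non-exceptional character. It must then occur in degree $d$.

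Finally, a Frobenius-stable class in top degree makes the top direct image of the Poincar\'e bundle large on infinitesimal neighbourhoods of the corresponding point of $\Pic A$. It turns out to be too large to be a torsion sheaf.

Singularities are handled by an alteration, together with Esnault's principle that classes supported in positive codimension carry no unit roots \cite{Es}. Fourier analysis of trace functions on algebraic groups is developed in \cite{FFK}. Slopes of Frobenius were applied to point counts on theta divisors in \cite{BBE}.

\subsection{Singularities of theta divisors}

\begin{theorem}\label{theta}
Let $(A,\Theta)$ be a principally polarized abelian variety over $k$, with $\Theta$ irreducible. Then $\Theta$ is normal, and
\[\rho_*\omega_X=\omega_\Theta\]
for every birational morphism $\rho:X\to\Theta$ from a normal variety. In other words, $\Theta$ has canonical singularities.
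\end{theorem}

Since $\Theta$ is Gorenstein, this says that it is pseudo-rational in the sense of Lipman and Teissier \cite{LT}, which is the form of rationality that does not refer to a resolution.

The problem of extending \cite{EL} to characteristic $p$ was raised by Hacon \cite[Remark 1.3]{Ha}, who proved that $(A,\Theta)$ is log canonical. He asked about $F$-rationality, a stronger property which is not addressed here. When $A$ has no supersingular factor, Watson and Hacon--Patakfalvi proved that $\Theta$ is even strongly $F$-regular (\cite{Wa}, \cite[Theorem 1.7]{HP2}). The new content of Theorem \ref{theta} therefore concerns abelian varieties with a supersingular factor.

\begin{corollary}\label{mult}
Let $(A,\Theta)$ be any principally polarized abelian variety of dimension $g$ over $k$, and let $m\ge1$. Every component of $\{x\mid \mathrm{mult}_x\Theta\ge m\}$ has codimension at least $m$ in $A$. There is a component of codimension $m$ if and only if $(A,\Theta)$ is a product of at least $m$ non-zero principally polarized abelian varieties. In particular, $\Theta$ has a point of multiplicity $g$ if and only if $(A,\Theta)$ is a product of elliptic curves.
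\end{corollary}

Over $\mathbb C$ this is due to Ein and Lazarsfeld, and the last assertion to Smith and Varley \cite{SV}. That assertion answers, for $\Theta$ itself, a question asked for pluri-theta divisors in \cite[Remark 1.2]{Ha}.

Section \ref{s2} is devoted to Theorem \ref{unit}. Section \ref{s3} provides the passage from \'etale to coherent cohomology, which is used in Section \ref{s4} to obtain Theorem \ref{main}. Theta divisors are treated in Section \ref{s5}.

\section{Proof of Theorem \ref{unit}}\label{s2}

\subsection{Preliminaries}

\begin{notation}\label{not}
In this section and the next, $k=\overline\FF_p$. We fix a prime $\ell\ne p$, embeddings of $\Qbar$ in $\Qbar_\ell$ and in $\Qbar_p$, and an identification of the residue field of $\Qbar_p$ with $k$. An algebraic number is called a \emph{unit} if it is a unit in the valuation ring of $\Qbar_p$.

A \emph{character} is a continuous homomorphism $\chi:\pi_1(A)\to\Qbar^{\,*}$ of finite order. It factors through the Galois group of an \'etale isogeny $A'\to A$. For a morphism $T\to A$ and $\lambda\in\{\ell,p\}$, we denote by $H^i_\lambda(T,\chi)$ the $\chi$-eigenspace of $H^i_{\text{\'et}}(T\times_AA',\Qbar_\lambda)$. It does not depend on $A'$, being the cohomology of the pullback to $T$ of a rank one local system on $A$. For $\lambda=\ell$ this local system is denoted $\cL_\chi$.

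If $A$ is defined over $\FF_q$, the Lang isogeny gives a surjection $\pi_1(A)\to A(\FF_q)$, compatible with abelian subvarieties defined over $\FF_q$. Thus characters of $A(\FF_q)$ are characters in the above sense, and every character arises in this way for a suitable $q$. Signs are chosen so that the geometric Frobenius $\Fr$ acts by $\chi(x)$ on the stalk of $\cL_\chi$ at $x\in A(\FF_q)$.
\end{notation}

\begin{definition}
A set of characters is \emph{thin} if it is a finite union of sets of the form $\{\chi\mid\chi_{|\pi_1(B)}=\eta\}$, where $B\subset A$ is a non-zero abelian subvariety and $\eta$ is a character of $\pi_1(B)$.
\end{definition}

We will use the following known results.

\noindent\textbf{(a) Generic vanishing for perverse sheaves} (Weissauer \cite{We}; see also \cite[Chapter 2]{FFK}). \emph{Let $K$ be a $\Qbar_\ell$-perverse sheaf on $A$, defined over a finite field. Then $H^i(A,K\otimes\cL_\chi)=0$ for all $i\ne0$ and all $\chi$ outside a thin set.}

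\noindent\textbf{(b) Divisibility} (Deligne's integrality theorem, in the form of \cite[Lemma 2.1]{Es}). \emph{Let $T$ be smooth and $W\subset T$ a nowhere dense closed subset, both defined over $\FF_q$. Then the eigenvalues of $\Fr$ on $H^i_W(T,\Qbar_\ell)$ are algebraic integers divisible by $q$.}

\noindent\textbf{(c) Unit roots.} \emph{Let $T$ be smooth and projective, with an action of a finite group $H$, all defined over $\FF_q$, and let $\kappa:H\to\Qbar^{\,*}$ be a homomorphism. The eigenvalues of $\Fr$ on the $\kappa$-eigenspace of $H^i(T,\Qbar_\ell)$ are algebraic integers. The number of units among them is the dimension of the $\kappa$-eigenspace of $H^i(T,\Qbar_p)$.}

Indeed, for $h\in H$ and $m\geq1$, the traces of $h\circ\Fr^m$ on the $\ell$-adic and the crystalline $H^i$ agree \cite{KM}. Hence the eigenvalues on the two $\kappa$-eigenspaces agree. Moreover $H^i(T,\QQ_p)$ becomes, after extension of scalars, the slope zero part of crystalline cohomology \cite[II.5]{Il}.

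\noindent\textbf{(d) Artin--Schreier theory.} \emph{Let $T$ be a proper $k$-scheme. The groups $H^i(T,\ZZ/p^n)$ are finite and vanish for $i>\dim T$. The space $H^i(T,\FF_p)\otimes k$ is the stable part of $H^i(T,\OO_T)$, that is, the largest subspace on which Frobenius is bijective.}

\begin{assumptions}\label{setup}
Let $f:X\to A$ be as in Theorem \ref{unit} and put $Z=f(X)$. The group $S=\{x\in A(k)\mid Z+x=Z\}$ is finite. We may replace $A$ by $A/S$, since tame characters of $\pi_1(A/S)$ restrict to tame characters of $\pi_1(A)$, and wild characters of $\pi_1(A)$ extend to wild characters of $\pi_1(A/S)$. Therefore we assume that
\begin{equation}\label{stab}
Z+x\neq Z\qquad\text{for all }x\in A(k),\ x\ne0.
\end{equation}

By de Jong's equivariant theorem \cite[Theorem 7.3]{dJ} there are a smooth projective variety $Y$, an alteration $Y\to X$ and a finite group $G\subset\mathrm{Aut}(Y)$ such that the composition
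\[a:Y\to X\to Z\subset A\]
is $G$-invariant and $k(Y)^G$ is purely inseparable over $k(Z)$.\footnote{Let $L$ be a normal closure of $k(X)/k(Z)$, with automorphism group $G_0$, and let $X_L$ be the normalization of $X$ in $L$. One applies de Jong's theorem to the closure of the image of $\mathrm{Spec}\,L$ in $\prod_{\gamma\in G_0}X_L$, on which $G_0$ acts by permuting the factors.} We fix a dense open set $U\subset Z$ such that $Y_U=a^{-1}(U)$ is finite over $U$, the group $G$ acts freely on $Y_U$, and $Y_U/G\to U$ is a universal homeomorphism.

Let $\FF_q$ be a field over which all these data, including the elements of $G$, are defined. For $x\in A(\FF_q)$ let $N(x)$ be the number of $\FF_q$-points of $Y/G$ above $x$. Then
\begin{equation}\label{N}
N(x)=1\ \text{ if }x\in U,\qquad N(x)=0\ \text{ if }x\notin Z.
\end{equation}
For a character $\chi$ of $A(\FF_q)$, the trace formula on $Y/G$ reads
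\begin{equation}\label{trace}
\widehat N(\chi):=\sum_{x\in A(\FF_q)}N(x)\chi(x)=\sum_i(-1)^i\,\mathrm{Tr}\bigl(\Fr\mid H^i_\ell(Y,\chi)^G\bigr).
\end{equation}
By (c), applied to the pullback to $Y$ of the Lang isogeny, the number of units among the eigenvalues on $H^i_\ell(Y,\chi)^G$ is $\dim H^i_p(Y,\chi)^G$.
\end{assumptions}

\subsection{First step: generic vanishing for $p$-adic \'etale cohomology}

\begin{proposition}\label{gv}
There is a thin set $\Sigma$ such that $H^i_p(Y,\chi)=0$ for all $i\ne d$ and all $\chi\notin\Sigma$.
\end{proposition}

\begin{proof}
By the decomposition theorem \cite{BBD}, the complex $Ra_*\Qbar_\ell[d]$ is the sum of its shifted perverse cohomology sheaves. Over $U$ it is perverse, because $a$ is finite there. Hence
\[Ra_*\Qbar_\ell[d]\cong K\oplus K',\]
where $K$ is the perverse cohomology in degree zero and $K'_{|U}=0$. Let $\Sigma$ be the thin set attached to $K$ by (a).

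Let $\chi\notin\Sigma$ and $i\neq d$. Then $H^i_\ell(Y,\chi)=H^{i-d}(A,K'\otimes\cL_\chi)$, so the restriction map $H^i_\ell(Y,\chi)\to H^i_\ell(Y_U,\chi)$ is zero. Let $T=Y\times_AA'$ be a cover as in Notation \ref{not}, and let $W\subset T$ be the preimage of $Z\smallsetminus U$. We have just seen that $H^i_\ell(Y,\chi)$ lies in the image of $H^i_W(T,\Qbar_\ell)$. By (b), none of its Frobenius eigenvalues is a unit. By (c), $H^i_p(Y,\chi)=0$.
\end{proof}

\subsection{Second step: finding a unit root}

\begin{proposition}\label{exist}
Let $\Sigma'$ be any thin set. There is a tame character $\chi\notin\Sigma'$ such that $H^i_p(Y,\chi)^G\ne0$ for some $i$.
\end{proposition}

\begin{proof}
Let $(B_j,\eta_j)$, for $j=1,\dots,s$, be the pairs defining $\Sigma'$. Choose points $b_j\in B_j(k)$ whose orders are distinct primes, different from $p$. For $I\subset\{1,\dots,s\}$ put $b_I=\sum_{j\in I}b_j$. We enlarge $\FF_q$ so that the $B_j$ and the $b_j$ are defined over it, and we let $D$ be the $p$-primary part of $A(\FF_q)$.

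For $t\in D$, the point $b_I+t$ is non-zero unless $I=\emptyset$ and $t=0$. By (\ref{stab}) the open set
\[U^\circ=U\smallsetminus\bigcup_{(I,t)\ne(\emptyset,0)}(Z-b_I-t)\]
is non-empty.

We need a rational point on $U^\circ$ without increasing $D$. Let $p^c$ annihilate $D$, and let $n$ be the order of Frobenius acting on the finite group $A[p^{c+1}](k)$. If $m\equiv1 \pmod n$, then
\[A(\FF_{q^m})[p^{c+1}]=A(\FF_q)[p^{c+1}]=D.\]
Thus $A(\FF_{q^m})$ has no element of order $p^{c+1}$, and its $p$-primary part is still $D$. For large $m$ the set $U^\circ(\FF_{q^m})$ is non-empty by the Lang--Weil estimate. Replacing $q$ by such a power, we may therefore choose $x_0\in U^\circ(\FF_q)$.

For each $j$ there is at most one character of $B_j(\FF_q)$ inducing $\eta_j$. Let $c_j$ be its value at $b_j$, and put $c_j=1$ if there is none. Then every character $\chi$ of $A(\FF_q)$ which belongs to $\Sigma'$ satisfies
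\begin{equation}\label{kill}
\prod_{j=1}^s\bigl(1-c_j\,\chi(-b_j)\bigr)=0.
\end{equation}

The tame characters of $A(\FF_q)$ are the characters of $A(\FF_q)/D$, and their number $h$ is prime to $p$. By orthogonality,
\[\frac1h\sum_{\chi\text{ tame}}\chi(-y)\widehat N(\chi)=\sum_{t\in D}N(y+t)\qquad\text{for all }y\in A(\FF_q).\]
Writing $c_I=\prod_{j\in I}c_j$ and expanding the product, we get
\begin{multline*}
\frac1h\sum_{\chi\text{ tame}}\chi(-x_0)\prod_{j=1}^s\bigl(1-c_j\,\chi(-b_j)\bigr)\,\widehat N(\chi)\\
=\sum_{I}\sum_{t\in D}(-1)^{|I|}c_I\,N(x_0+b_I+t)=1.
\end{multline*}
The last equality follows from (\ref{N}) and the choice of $x_0$.

Each term of the sum on the left is an algebraic integer, and $h$ is a unit. Hence at least one term is a unit. The corresponding character $\chi$ is not in $\Sigma'$, by (\ref{kill}), and $\widehat N(\chi)$ is a unit. By (\ref{trace}) some eigenvalue on some $H^i_\ell(Y,\chi)^G$ is a unit, and therefore $H^i_p(Y,\chi)^G\neq0$.
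\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{unit}}
Put
\[e(\chi)=\sum_i(-1)^i\dim H^i_p(Y,\chi)^G.\]

\begin{lemma}\label{euler}
If $\psi$ is wild, then $e(\chi\psi)=e(\chi)$ for every character $\chi$.
\end{lemma}

\begin{proof}
Take $q$ such that $\chi$ and $\psi$ are characters of $A(\FF_q)$. The $L$-function of the pullback of $\cL_\chi$ to $Y/G$ is
\[L(\chi,t)=\prod_i\det\bigl(1-t\,\Fr\mid H^i_\ell(Y,\chi)^G\bigr)^{(-1)^{i+1}}.\]
The $i$-th determinant reduces to a polynomial in $k[t]$ with constant term $1$ and degree $\dim H^i_p(Y,\chi)^G$. So $L(\chi,t)$ reduces to a rational function of degree $-e(\chi)$. The values of $\psi$ are $p$-power roots of unity, and reduce to $1$. Hence the Euler products of $L(\chi,t)$ and $L(\chi\psi,t)$ have the same reduction.
\end{proof}

\begin{lemma}\label{descend}
For every character $\chi$, the pullback $H^d_p(Z,\chi)\to H^d_p(Y,\chi)^G$ is surjective.
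\end{lemma}

\begin{proof}
Using the same notation for cohomology with compact supports, we have a commutative diagram
\[\begin{CD}
H^d_{p,c}(U,\chi)@>>>H^d_p(Z,\chi)\\
@VVV@VVV\\
H^d_{p,c}(Y_U,\chi)^G@>>>H^d_p(Y,\chi)^G.
\end{CD}\]
The left arrow is bijective: $Y_U\to U$ is an \'etale $G$-cover followed by a universal homeomorphism, and the coefficients have characteristic zero. The scheme $Y\smallsetminus Y_U$ is proper of dimension less than $d$, so $H^d_p(Y\smallsetminus Y_U,\chi)=0$ by (d). Thus the bottom arrow is surjective, and so is the right one.
\end{proof}

Now let $\Sigma$ be the thin set of Proposition \ref{gv}, defined by pairs $(B_j,\eta_j)$. Let $\Sigma'$ be the thin set obtained by replacing each $\eta_j$ with its tame part. If $\chi$ is tame and $\chi\notin\Sigma'$, then $\chi\psi\notin\Sigma$ for every wild $\psi$. Hence
\begin{equation}\label{onlyd}
e(\chi\psi)=(-1)^d\dim H^d_p(Y,\chi\psi)^G\qquad\text{for all wild }\psi.
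\end{equation}
Take the character $\chi$ given by Proposition \ref{exist} for this $\Sigma'$. Since $\chi\notin\Sigma$, the non-zero group provided by that proposition is $H^d_p(Y,\chi)^G$, and so $e(\chi)\ne0$. By Lemma \ref{euler} and (\ref{onlyd}), we have $H^d_p(Y,\chi\psi)^G\ne0$ for every wild $\psi$. By Lemma \ref{descend} the composition
\[H^d_p(Z,\chi\psi)\to H^d_p(X,\chi\psi)\to H^d_p(Y,\chi\psi)\]
is non-zero. This proves Theorem \ref{unit}.\qed

\section{Unit roots and the Poincar\'e line bundle}\label{s3}

We keep the hypotheses of Theorem \ref{unit}, without assuming (\ref{stab}), and we fix a tame character $\chi$ as in its conclusion. For a vector bundle $E$ on $A$ we abbreviate $H^d(X,f^*E)$ to $H^d(X,E)$. The absolute Frobenius is denoted $F$.

Let $\sigma:A_\chi\to A$ be the cyclic \'etale isogeny defined by $\chi$. Its degree is prime to $p$, so $\sigma_*\OO$ is a sum of eigensheaves. Let $M\in\Pic A$ be the one corresponding to the reduction of $\chi$, which takes values in $k^*$. Recall that a vector bundle is \emph{unipotent} if it has a filtration with graded pieces $\OO_A$.

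\begin{lemma}\label{count}
Let $\nu:A'\to A$ be an \'etale isogeny whose degree is a power of $p$. Let $E$ be a unipotent bundle on $A$ such that $F^{e*}E$ is trivial for some $e$. Then
\[\dim H^d(X,M\otimes\nu_*\OO_{A'}\otimes E)\ \ge\ \deg\nu\cdot\mathrm{rk}\,E.\]
\end{lemma}

\begin{proof}
Increase $e$ so that $p^e\equiv1$ modulo the order of $\chi$, and put $\cM=M\otimes\nu_*\OO_{A'}$. The $p^e$-th power map of the \'etale algebra $\sigma_*\OO\otimes\nu_*\OO$ induces an isomorphism $F^{e*}\cM\cong\cM$. It gives a semilinear endomorphism $\varphi$ of $H=H^d(X,\cM)$. Write $H=H_s\oplus H_n$, where $\varphi$ is bijective on $H_s$ and nilpotent on $H_n$.

We first show that
\begin{equation}\label{stable}
\dim H_s\ge\deg\nu.
\end{equation}
Let $\widetilde X=X\times_AA_\chi\times_AA'$. By (d), $H_s$ is the $\chi$-eigenspace of $H^d(\widetilde X,\FF_p)\otimes k$. Now $H^d(\widetilde X,\ZZ_p)$ is finitely generated and its reduction modulo $p$ injects in $H^d(\widetilde X,\FF_p)$. Moreover the projector attached to $\chi$ is $p$-integral, because $\chi$ is tame. Therefore $\dim H_s$ is at least the dimension of the $\chi$-eigenspace of $H^d(\widetilde X,\Qbar_p)$. This eigenspace is $\bigoplus_\psi H^d_p(X,\chi\psi)$, where $\psi$ runs over the $\deg\nu$ characters of the Galois group of $\nu$. Every summand is non-zero by the choice of $\chi$, and (\ref{stable}) follows.

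Next, let $0=E_0\subset\dots\subset E_r=E$ be a filtration with $E_i/E_{i-1}\cong\OO_A$. On $A$, the kernel of a surjection from a trivial bundle to $\OO_A$ is trivial. By descending induction, $F^{e*}E_i=V_i\otimes\OO_A$ for a flag of vector spaces with $\dim V_i=i$. Pullback by $F^e$, followed by the projection to $H_s$, defines semilinear maps
\[u_i:H^d(X,\cM\otimes E_i)\to H\otimes V_i\to H_s\otimes V_i.\]
They fit in a commutative diagram
\[\begin{CD}
H^d(X,\cM\otimes E_{i-1})@>>>H^d(X,\cM\otimes E_i)@>>>H@>>>0\\
@VV{u_{i-1}}V@VV{u_i}V@VVV\\
H_s\otimes V_{i-1}@>>>H_s\otimes V_i@>>>H_s@>>>0.
\end{CD}\]
The top row is exact because $d=\dim X$. The right arrow is $\varphi$ followed by the projection, so it is surjective. By induction every $u_i$ is surjective. As $k$ is perfect, this gives $\dim H^d(X,\cM\otimes E)\ge r\dim H_s$, and we conclude by (\ref{stable}).
\end{proof}

Let $\widehat A=\Pic A$, let $g=\dim A$, and let $\cP$ be the normalized Poincar\'e bundle on $A\times\widehat A$. For a finite subgroup scheme $T\subset\widehat A$ put
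\[E_T=p_{A*}(\cP_{|A\times T}).\]
This is a vector bundle of rank $|T|$. It is isomorphic to $\nu_*\OO$, where $\nu$ is the isogeny dual to $\widehat A\to\widehat A/T$ \cite[(3.4)]{Mu}. The kernel of $\nu$ is the Cartier dual of $T$.

\begin{proposition}\label{length}
Let $T_n\subset\widehat A$ be the kernel of the $n$-th relative Frobenius. Then
\[\dim H^d(X,M\otimes E_{T_n})\ge p^{ng}.\]
\end{proposition}

\begin{proof}
The group scheme $T_n$ is connected of order $p^{ng}$. Since $k$ is perfect, it splits as $T'\times T''$, with $T'$ of multiplicative type and $T''$ unipotent. By the biadditivity of $\cP$ we have $E_{T_n}\cong E_{T'}\otimes E_{T''}$.

The Cartier dual of $T'$ is \'etale. So $E_{T'}=\nu_*\OO$ for an \'etale isogeny $\nu$ of degree $|T'|$.

The bundle $E_{T''}$ is unipotent, because $T''$ is supported at the origin. View $F^e$ as a $k$-isogeny $A^{(p^{-e})}\to A$. Its dual is the $e$-th Verschiebung $\widehat A\to\widehat A^{(p^{-e})}$, which kills the unipotent group $T''$ for large $e$. For such $e$ the bundle $(F^e\times\mathrm{id})^*\cP$ is trivial on $A^{(p^{-e})}\times T''$, and hence $F^{e*}E_{T''}$ is trivial.

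Lemma \ref{count} now gives the lower bound $|T'|\cdot|T''|=p^{ng}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

Let $d=\dim X$. The space $H^0(X,\omega_X\otimes f^*P)$ is dual to $H^d(X,f^*P^{-1})$. So we have to show that
\begin{equation}\label{goal}
H^d(X,f^*P)\ne0\qquad\text{for all }P\in\Pic A.
\end{equation}

\noindent\textbf{Reduction to $\overline\FF_p$.} Suppose that (\ref{goal}) fails for some $P$. Spread out $X$, $A$, $f$, $f(X)$ and $P$ over a finitely generated $\FF_p$-subalgebra of $k$. Over a dense open subset of the base, the geometric fibres of $X$ are integral of dimension $d$ and generically finite onto their images. These images have finite stabilizers, and $H^d(X,f^*P)$ still vanishes by semicontinuity. A closed point of this open set gives a counterexample to (\ref{goal}) over $\overline\FF_p$. Hence we may assume that $k=\overline\FF_p$.

\noindent\textbf{Last step.} Let $M$ be as in Section \ref{s3} and consider the coherent sheaf
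\[\cR=R^dp_{\widehat A*}\bigl(p_X^*f^*M\otimes(f\times\mathrm{id})^*\cP\bigr)\]
on $\widehat A$. As a top direct image, it commutes with every base change. Its fibre at $P$ is $H^d(X,f^*(M\otimes P))$, so (\ref{goal}) means that its support is the whole of $\widehat A$.

Let $\mathfrak m$ be the ideal of the origin. The subscheme $T_n$ is defined by the Frobenius power $\mathfrak m^{[p^n]}$, which contains $\mathfrak m^{gp^n}$. By base change and Proposition \ref{length},
\[\mathrm{length}\,(\cR/\mathfrak m^{gp^n}\cR)\ \ge\ \mathrm{length}\,(\cR\otimes\OO_{T_n})=\dim H^d(X,M\otimes E_{T_n})\ \ge\ p^{ng}\]
for all $n$. The Hilbert--Samuel polynomial of $\cR$ at the origin therefore has degree $g$. So the support of $\cR$ has dimension $g$, and equals $\widehat A$.\qed

\section{Proof of Theorem \ref{theta} and Corollary \ref{mult}}\label{s5}

With Theorem \ref{main} at hand, we follow the arguments of \cite{EL}. The field $k$ is again an arbitrary algebraically closed field of characteristic $p$.

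\subsection{Proof of Theorem \ref{theta}}
The divisor $\Theta$ is reduced, since $\chi(\OO_A(\Theta))=1$ and $\Theta$ is irreducible. It is not fibred by tori, since it is ample.

Let $\rho:X\to\Theta$ be birational, with $X$ normal. The trace map identifies $\rho_*\omega_X$ with $J\cdot\omega_\Theta$ for an ideal $J\subset\OO_\Theta$, where $\omega_\Theta\cong\OO_\Theta(\Theta)$. For $y\in A(k)$, $y\ne0$, let $\Theta_y$ be the translate of $\Theta$ by $y$, and let $P_y=\OO_A(\Theta_y-\Theta)$. This is a non-trivial element of $\Pic A$, so it has no cohomology. Therefore the restriction
\[H^0(A,\OO_A(\Theta_y))\to H^0(\Theta,\omega_\Theta\otimes P_y)\]
is an isomorphism of one-dimensional spaces.

By Theorem \ref{main}, $H^0(\Theta,J\cdot\omega_\Theta\otimes P_y)\ne0$. Thus the equation of $\Theta_y$ vanishes on the zero locus of $J$, for every $y\ne0$. No point lies on all these translates. Hence $J=\OO_\Theta$, that is, $\rho_*\omega_X=\omega_\Theta$.

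When $\rho$ is the normalization, $J$ is the conductor. So $\Theta$ is normal. For general $\rho$, the equality says that a local generator of $\omega_\Theta$ has no pole on $X$, which is the definition of canonical singularities.\qed

\subsection{Proof of Corollary \ref{mult}}
Suppose first that $\Theta$ is irreducible. Let $W\subset A$ be a subvariety of codimension $c$, and let $\mu$ be the multiplicity of $\Theta$ at its generic point. We claim that
\begin{equation}\label{bound}
\mu\le c,\qquad\text{and}\qquad\mu\le c-1\ \text{ if }c\ge2.
\end{equation}
This is clear for $c\le1$. Suppose that $\mu\ge c\ge2$, and let $\Theta'$ be the strict transform of $\Theta$ in the blow-up of $A$ along $W$, with exceptional divisor $E$. Over the generic point of $W$, adjunction identifies $\omega_{\Theta'}$ with the pullback of $\omega_\Theta$ twisted by $(c-1-\mu)E$, and $E$ meets $\Theta'$. The canonical sheaf of the normalization of $\Theta'$ pushes forward to a subsheaf of $\omega_{\Theta'}$. So a generator of $\omega_\Theta$ has a pole on this normalization, contradicting Theorem \ref{theta}.

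In general, $(A,\Theta)$ is a product of non-zero principally polarized abelian varieties $(A_i,\Theta_i)$, for $i=1,\dots,r$, with $\Theta_i$ irreducible.\footnote{The usual proof works in any characteristic. If $\Theta=D+D'$ with $D$ and $D'$ effective and non-zero, then both are nef. So the eigenvalues of the symmetric endomorphism $\phi_\Theta^{-1}\phi_D$ are algebraic integers all of whose conjugates lie in $[0,1]$. This endomorphism is therefore a non-trivial idempotent, and it splits the polarization.} Let $W$ be a component of the locus of points of multiplicity at least $m$. Let $c_i$ be the codimension of its projection to $A_i$, and let $\mu_i$ be the multiplicity of $\Theta_i$ along that projection. By (\ref{bound}),
\[m\le\sum_i\mu_i\le\sum_ic_i\le\mathrm{codim}_A W.\]
If $\mathrm{codim}_AW=m$, then $\mu_i=c_i$ for all $i$. By (\ref{bound}) this forces $c_i\le1$ for all $i$, and hence $r\ge m$. Conversely, if $r\ge m$, then $\Theta$ has multiplicity $m$ along $\Theta_1\times\dots\times\Theta_m\times A_{m+1}\times\dots\times A_r$, which has codimension $m$. The last assertion is the case $m=g$.\qed

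\begin{thebibliography}{99}

\bibitem{AD} E. Arbarello and C. De Concini, Another proof of a conjecture of S. P. Novikov on periods of abelian integrals on Riemann surfaces, Duke Math. J. \textbf{54} (1987), 163--178.

\bibitem{Ba1} J. Baudin, Generic vanishing theory in positive characteristic, arXiv:2507.00771.

\bibitem{Ba2} J. Baudin, On the Euler characteristic of weakly ordinary varieties of maximal Albanese dimension, preprint (2025).

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, Ast\'erisque \textbf{100} (1982).

\bibitem{BBE} P. Berthelot, S. Bloch and H. Esnault, On Witt vector cohomology for singular varieties, Compos. Math. \textbf{143} (2007), 363--392.

\bibitem{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{EL} L. Ein and R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

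\bibitem{Es} H. Esnault, Deligne's integrality theorem in unequal characteristic and rational points over finite fields, Ann. of Math. \textbf{164} (2006), 715--730.

\bibitem{Fi} S. Filipazzi, Generic vanishing fails for surfaces in positive characteristic, Boll. Unione Mat. Ital. \textbf{11} (2018), 179--189.

\bibitem{FFK} A. Forey, J. Fres\'an and E. Kowalski, Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution, arXiv:2109.11961.

\bibitem{GL} M. Green and R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, Invent. Math. \textbf{90} (1987), 389--407.

\bibitem{Ha} C. Hacon, Singularities of pluri-theta divisors in char $p>0$, arXiv:1112.2219.

\bibitem{HK} C. Hacon and S. Kov\'acs, Generic vanishing fails for singular varieties and in characteristic $p>0$, arXiv:1212.5105.

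\bibitem{HP1} C. Hacon and Zs. Patakfalvi, Generic vanishing in characteristic $p>0$ and the characterization of ordinary abelian varieties, Amer. J. Math. \textbf{138} (2016), 963--998.

\bibitem{HP2} C. Hacon and Zs. Patakfalvi, Generic vanishing in characteristic $p>0$ and the geometry of theta divisors, arXiv:2009.12041.

\bibitem{Il} L. Illusie, Complexe de de Rham--Witt et cohomologie cristalline, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 501--661.

\bibitem{KM} N. Katz and W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, Invent. Math. \textbf{23} (1974), 73--77.

\bibitem{KV} Y. Kawamata and E. Viehweg, On a characterization of an abelian variety in the classification theory of algebraic varieties, Compos. Math. \textbf{41} (1980), 355--359.

\bibitem{LT} J. Lipman and B. Teissier, Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals, Michigan Math. J. \textbf{28} (1981), 97--116.

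\bibitem{Mu} S. Mukai, Duality between $D(X)$ and $D(\widehat X)$ with its application to Picard sheaves, Nagoya Math. J. \textbf{81} (1981), 153--175.

\bibitem{SV} R. Smith and R. Varley, Multiplicity $g$ points on theta divisors, Duke Math. J. \textbf{82} (1996), 319--326.

\bibitem{Wa} A. M. Watson, Irreducible theta divisors of PPAV's are strongly F-regular, arXiv:1605.09657.

\bibitem{We} R. Weissauer, Vanishing theorems for constructible sheaves on abelian varieties over finite fields, Math. Ann. \textbf{365} (2016), 559--578.

\end{thebibliography}
\end{document}
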